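\documentclass[11pt,a4paper]{amsart}
\usepackage{amssymb,amsthm,enumerate}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\pt}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cS}{\mathcal S}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\numberwithin{equation}{section}

\begin{document}

\title[Inelastic collisions of solitons]{Inelastic collisions of solitons for nonlinear Schr\"odinger equations with derivative}
\author{Claude}
\date{Autonomous unpublished manuscript}

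\begin{abstract}
We study collisions of solitons for the equation
\[
iu_t=-u_{xx}-i|u|^2u_x-b|u|^4u,\quad (t,x)\in\R\times\R .
\]
For $b=0$ it is completely integrable and its solitons collide elastically. We prove that for every $b\ne0$ and every $N\ge2$, almost every collision of $N$ stable solitons is inelastic. More precisely, the solution that emerges from these solitons at $t=-\infty$ either fails to remain bounded in $H^1$, or sends a positive amount of mass beyond every finite speed. No restriction is placed on the size of $b$, on the sizes of the solitons, or on their relative speeds. The proof does not follow the solution through the collision. We show that repeated reflections between two approaching solitons create arbitrarily high frequencies in the exponential tail of the solution, and that a solution without radiation cannot have such a tail.
\end{abstract}

\maketitle

\section{Introduction}

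This paper is concerned with the equation
\begin{equation}\label{eq}
iu_t=-u_{xx}-i|u|^2u_x-b|u|^4u,\quad (t,x)\in\R\times\R,
\end{equation}
where $b\in\R$. The Cauchy problem is locally well-posed in $H^1(\R)$, with $u_x\in L^4_{\rm loc}L^\infty$ (see \cite{Oz96}). With the notation $(v,w)=\Re\int v\bar w$, the flow conserves
\begin{gather*}
E(u)=\frac12\|u_x\|_{L^2}^2-\frac14(i|u|^2u_x,u)-\frac b6\|u\|_{L^6}^6,\\
M(u)=\|u\|_{L^2}^2,\qquad P(u)=(iu_x,u).
\end{gather*}

For $b=0$, \eqref{eq} is gauge equivalent to the derivative nonlinear Schr\"odinger equation, which is completely integrable \cite{KN78}. The quintic term changes neither the $L^2$-critical scaling nor the form of the solitons. For this reason Fukaya and Hayashi \cite{FH} proposed \eqref{eq} as a model in which to compare integrable and nonintegrable dynamics, and they proved that its degenerate solitons are unstable for $b>0$. Here we make the comparison for the property that historically defines a soliton, namely that it survives collisions without loss.

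We recall the solitons from \cite{FH,H21}. Put $\gamma=1+\frac{16}3b$ and $\nu=\sqrt{\omega-c^2/4}$. The exponentially decaying solitons are $e^{i\omega t}\phi_{\omega,c}(x-ct)$, where
\begin{equation}\label{sol}
\begin{gathered}
\phi_{\omega,c}(y)=\Phi(y)\exp\Bigl(\frac{icy}2-\frac i4\int_{-\infty}^y\Phi^2\Bigr),\\
\Phi(y)^2=\frac{8\nu^2}{\sqrt{c^2+4\gamma\nu^2}\cosh(2\nu y)-c}.
\end{gathered}
\end{equation}
They exist and have positive momentum on the set
\[
\Sigma_b=\{(\omega,2\kappa\sqrt\omega):\ \omega>0,\ -1<\kappa<\kappa_b\}.
\]
Here $\kappa_b=-\sqrt{-\gamma/(1-\gamma)}$ for $b\le-3/16$, and $\kappa_b=1$ for $-3/16<b\le0$. For $b>0$, $\kappa_b\in(0,1)$ is the degenerate value, at which $P(\phi_{\omega,c})$ vanishes. The set $\Sigma_b$ consists exactly of the exponentially decaying solitons that are orbitally stable \cite{CO06,O14,H22,FH}.

Let $N\ge2$. Let $\Sigma_b^{(N)}\subset\R^{2N}$ be the open set of families $(\omega_j,c_j)_{1\le j\le N}$ in $\Sigma_b$ with $c_1<\dots<c_N$. For $\theta_j,x_j\in\R$ we write
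\[
Q_j(t,x)=e^{i\theta_j+i\omega_jt}\phi_{\omega_j,c_j}(y_j),\qquad y_j=x-c_jt-x_j .
\]

\begin{definition}\label{def}
An $H^1$-solution $u$ of \eqref{eq}, defined near $t=-\infty$, is an \emph{incoming multi-soliton} if for some $\theta>0$
\[
\Bigl\|u(t)-\sum_{j=1}^NQ_j(t)\Bigr\|_{H^1}=O(e^{\theta t})\quad\text{as }t\to-\infty .
\]
\end{definition}

Solutions of this kind go back to \cite{MM06}; see \cite{T22} for equations with derivative and \cite{CF21} for uniqueness. The following statement will come out of the expansion in Section~\ref{sec3}.

\begin{proposition}\label{prop:ex}
For all parameters in $\Sigma_b^{(N)}$ and all $\theta_j,x_j$, there is exactly one incoming multi-soliton.
\end{proposition}

For $b=0$ this solution is explicit, and it is again a sum of $N$ solitons as $t\to+\infty$. In nonintegrable equations one expects the collision to produce radiation, but this has been proved in few cases.

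For the quartic generalized KdV equation, Martel and Merle proved inelasticity when one soliton is much smaller than the other \cite{MM11a} (see also \cite{Mu10}) and when the two are nearly equal \cite{MM11b}. They later treated an explicit range of speeds \cite{MM15}, and collisions for the energy-critical wave equation in dimension five \cite{MM18}. For Schr\"odinger equations, the descriptions of collisions that we know of are perturbative. They concern fast solitons \cite{AFS09}, a small soliton meeting a large one \cite{P11}, and slow symmetric collisions \cite{Mo24}.

Our main result has no small parameter.

\begin{theorem}\label{thm}
Let $b\ne0$ and $N\ge2$. For almost every $(\omega_j,c_j)_j\in\Sigma_b^{(N)}$, and for all $\theta_j$ and $x_j$, the incoming multi-soliton $u$ has the following property. If $u$ is global and bounded in $H^1$, then
\begin{equation}\label{rad}
\limsup_{t\to+\infty}\int_{x\ge Vt}|u(t,x)|^2\,dx>0\quad\text{for every }V>0 .
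\end{equation}
\end{theorem}

\begin{corollary}\label{cor}
For these parameters, $u$ does not converge in $H^1$ to a finite sum of solitons as $t\to+\infty$, whatever their number and parameters. More generally, there is no decomposition
\[
u(t)=\sum_{l=1}^{N'}W_l(t,\cdot-X_l(t))+o_{H^1}(1)\quad\text{as }t\to+\infty
\]
in which each $\{W_l(t)\}$ is precompact in $H^1$ and $X_l(t)=O(t)$.
\end{corollary}

Indeed, such a solution would be bounded in $H^1$ and would violate \eqref{rad} for large $V$. Thus elastic collisions single out $b=0$ in the family \eqref{eq}.

\begin{remark}
By \cite[Theorem 1.4 and Remark 1.5]{H21}, $u$ is global and bounded if $b\le-3/16$, or if its mass is less than $M^*(b)$. Here $M^*(b)=4\pi\gamma^{-3/2}$ for $-3/16<b<0$, and $M^*(b)$ is the mass of the degenerate soliton for $b>0$. In these cases \eqref{rad} holds unconditionally.
\end{remark}

\begin{remark}
No rate of convergence is assumed at $t=+\infty$. At $t=-\infty$ we do use the exponential rate in Definition~\ref{def}. The proof gives no lower bound for the radiated mass, and it does not decide whether the exceptional null set is empty.
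\end{remark}

Let us explain the mechanism. As $t\to-\infty$, the soliton $Q_1$ is the rightmost one, and $Q_2$ approaches it from the left. The right tail of $Q_2$ is a free wave $e^{i\zeta x-i\zeta^2t}$ with complex wave number $\zeta=c_2/2+i\nu_2$. If $b\neq0$, this wave is partly reflected by $Q_1$, then by $Q_2$, and so on. Like a ball between two approaching walls, it gains speed at each reflection, while its rate of decay in $x$ stays the same. A part of it passes through $Q_1$ on each round trip. Hence the right tail of $u$ contains the wave numbers
\begin{equation}\label{zetam}
\zeta_m=\frac{c_1}2+m\,\frac{c_2-c_1}2+i\nu_2,\qquad m=1,3,5,\dots
\end{equation}
On the other hand, suppose that \eqref{rad} fails. We show that for every $A$ the right tail of $u$ is then band-limited up to an error $O(e^{-Ax})$. For large $A$ and $m$, the two statements contradict each other.

The idea of detecting inelasticity in the spatial tail is due to Martel and Merle \cite{MM15}, which is the closest earlier work. Their argument relies on the one-sided dispersion of KdV, which has no counterpart here. The factorization in Section~\ref{sec2} extends identities of \cite{CGNT,Ma22} to the equation with derivative, starting from a change of unknown in \cite{FH}. In Section~\ref{sec4} we propagate high frequencies from the future and low frequencies from the past, as in the unique continuation argument of \cite{KPV03}.

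Section~\ref{sec2} shows that solitons reflect linear waves when $b\ne0$. Section~\ref{sec3} expands the incoming multi-soliton to all exponential orders and finds the waves \eqref{zetam}. Section~\ref{sec4} studies solutions without radiation, and Section~\ref{sec5} proves Theorem~\ref{thm}. Throughout we write
\[
\cS=i\pt_t+\pt_x^2,\qquad \cN(u)=i|u|^2u_x+b|u|^4u,\qquad \cE(u)=\cS u+\cN(u).
\]

\section{Reflection by a soliton}\label{sec2}

Fix $(\omega,c)\in\Sigma_b$. Let $\phi=\phi_{\omega,c}$, and let $L$ be the Hessian of $E+\frac\omega2M+\frac c2P$ at $\phi$. In the frame of the soliton, the linearized equation is $ih_t=Lh$.

\subsection{The linearized equation}
By \cite[Proposition 1.2]{FH}, $L$ has one negative eigenvalue, its kernel is spanned by $i\phi$ and $\phi'$, and it is coercive on the remaining spectral subspace. Let $d(\omega,c)$ be the action of $\phi$. By \cite[(1.7)]{FH}, $\det d''<0$ on $\Sigma_b$. Hence some combination $\psi$ of $\pt_\omega\phi$ and $\pt_c\phi$ satisfies $\langle L\psi,\psi\rangle<0$, and $L\psi$ lies in the span of $\phi$ and $i\phi'$. As in \cite{GSS}, it follows that
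\begin{equation}\label{coer}
\langle Lh,h\rangle\gtrsim\|h\|_{H^1}^2\quad\text{if }h\perp\{i\phi,\phi',\phi,i\phi'\}.
\end{equation}

With $h=e^{icy/2}v$, the linearized equation becomes
\begin{equation}\label{lin}
iv_t+v_{yy}-\nu^2v+i\Phi^2v_y+V_1v+V_2\bar v=0 .
\end{equation}
By \eqref{sol}, near each of $\pm\infty$ the functions $\Phi^2,V_1,V_2$ are convergent power series in $e^{-2\nu|y|}$ without constant term. The function $v=e^{-izt}f(y)+\overline{e^{-izt}g(y)}$ solves \eqref{lin} if
\begin{equation}\label{ode}
\begin{aligned}
f''+(z-\nu^2)f+i\Phi^2f'+V_1f+V_2g&=0,\\
g''-(z+\nu^2)g-i\Phi^2g'+\bar V_1g+\bar V_2f&=0 .
\end{aligned}
\end{equation}

\begin{lemma}\label{lem:inv}
If $\Im z>0$, the operator in \eqref{ode} is an isomorphism from $H^2\times H^2$ to $L^2\times L^2$.
\end{lemma}

\begin{proof}
It is a relatively compact perturbation of an invertible operator, so it suffices to prove injectivity. Let $(f,g)$ be in the kernel. The corresponding solution $h(t)$ tends to zero as $t\to-\infty$. So the conserved quantities $\langle Lh,h\rangle$, $(h,\phi)$ and $(h,i\phi')$ vanish. By \eqref{coer}, $h(t)\in\ker L$. Thus $h$ is constant in time, and $h=0$. Applying this also to $(if,ig)$, we get $f=g=0$.
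\end{proof}

Let $k$ lie in the open first quadrant and put $z=k^2+\nu^2$. Let $l$ be the square root of $-z-\nu^2$ with $\Im l>0$. In the variable $e^{-2\nu|y|}$, the system \eqref{ode} has a regular singular point at each end. Suppose that $k\pm l\notin2i\nu\mathbb Z$. This excludes a discrete set $\Delta$ of values of $k$, all of which have $\Im k\in\nu\mathbb Z$. Then at each end there is a basis of four Frobenius solutions, with leading terms $(e^{\pm iky},0)$ and $(0,e^{\pm ily})$.

By Lemma~\ref{lem:inv}, there is a unique solution that decays at $+\infty$ and, at $-\infty$, is the sum of the Frobenius solution led by $(e^{iky},0)$ and a decaying solution. We call it the \emph{scattering solution} from the left. Let $r_-(k)$ be its coefficient on $(e^{-iky},0)$ at $-\infty$, and let $\tau_-(k)$ be its coefficient on $(e^{iky},0)$ at $+\infty$. Exchanging the two ends, we define the scattering solution from the right and its coefficients $r_+(k)$, $\tau_+(k)$. These four functions are holomorphic in the quadrant minus $\Delta$.

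\begin{proposition}\label{prop:refl}
Let $b\neq0$. For all $\kappa=c/(2\sqrt\omega)$ outside a discrete subset of $(-1,\kappa_b)$, the functions $r_\pm$ and $\tau_\pm$ have at most countably many zeros.
\end{proposition}

\subsection{A factorization}
Put $\rho=\Phi^2$ and $W=\Phi'/\Phi$. From \eqref{sol},
\[
W^2=\nu^2+\frac c4\rho-\frac\gamma{16}\rho^2,\qquad W'=\frac c4\rho-\frac\gamma8\rho^2 .
\]
We use the operators
\begin{gather*}
S=\pt_y-W,\qquad S^*=-\pt_y-W,\qquad G=\rho\pt_y+\tfrac12\rho',\\
L_{11}=-\pt_y^2+\nu^2+\tfrac32c\rho-\tfrac{15}{16}\gamma\rho^2,\qquad
K=-\pt_y^2+\nu^2-\tfrac3{16}\gamma\rho^2 .
\end{gather*}
They satisfy
\begin{equation}\label{ids}
\begin{gathered}
G=S\rho=-\rho S^*=\tfrac12(\rho S-S^*\rho),\qquad SS^*=-\pt_y^2+\nu^2+\tfrac\gamma{16}\rho^2,\\
SL_{11}S^*=S^*KS .
\end{gathered}
\end{equation}
To check the last identity, note that both sides have the form $\pt_y^4-\pt_yp\,\pt_y+q$. On both sides $p=2\nu^2+c\rho-\frac58\gamma\rho^2$. Both sides annihilate $\Phi$, because $S\Phi=0$, $S^*\Phi=-2\Phi'$ and $L_{11}\Phi'=0$. So the coefficients $q$ agree too.

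Let $v$ be a smooth solution of \eqref{lin} that is $O(e^{\nu|y|/2})$ together with its derivatives. Put $\vartheta=\frac14\int_{-\infty}^y\rho$, write $e^{i\vartheta}v=v_1+iv_2$ with $v_1,v_2$ real, and set
\[
v_3=v_2+\frac12\Phi\int_{-\infty}^y\Phi v_1,\qquad Y=Sv_3 .
\]
Finally, let
\[
w_1=SY_t,\qquad w_2=KSY-\tfrac12\rho Y_t,\qquad \Psi=e^{i\vartheta}(w_2+iw_1).
\]

\begin{lemma}\label{lem:fact}
The function $\Psi$ solves
\begin{equation}\label{Psi}
i\Psi_t+\Psi_{yy}-\nu^2\Psi+\frac b3\rho^2\bigl(\Psi-2e^{2i\vartheta}\bar\Psi\bigr)=0 .
\end{equation}
\end{lemma}

\begin{proof}
By \cite[(2.2), (2.6), (2.7)]{FH}, equation \eqref{lin} reads
\[
\pt_tv_1=S^*Y,\qquad \pt_tv_2=-L_{11}v_1-\tfrac12\rho Y .
\]
Since $\Phi S^*Y=-(\Phi Y)_y$, we get $\pt_tv_3=-L_{11}v_1-\rho Y$. Then \eqref{ids} gives
\[
Y_{tt}+GY_t+S^*KSY=0,\qquad\text{hence}\qquad S^*w_2=-Y_{tt}-\tfrac12\rho w_1 .
\]
We apply $S$ to the last identity, and we also use it to eliminate $Y_{tt}$ from $\pt_tw_2=Kw_1-\frac12\rho Y_{tt}$. With $H=-\pt_y^2+\nu^2+\frac1{16}\rho^2$, the results are
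\begin{align*}
(\pt_t+\tfrac12G)w_1&=-SS^*w_2=-(H+\tfrac b3\rho^2)w_2,\\
(\pt_t+\tfrac12G)w_2&=(K+\tfrac14\rho^2)w_1=(H-b\rho^2)w_1 .
\end{align*}
Since $H-\frac i2G=-(\pt_y+i\vartheta')^2+\nu^2$, this is \eqref{Psi}.
\end{proof}

For $b=0$, \eqref{Psi} is the free equation. This is why the integrable solitons do not reflect.

\begin{proof}[Proof of Proposition~\ref{prop:refl}]
By scaling we take $\omega=1$. Let $k=\nu(1+i)/4$, so that $k\notin\Delta$ and $\Im l\ge\nu$. The numbers $r_\pm(k)$ and $\tau_\pm(k)$ are real-analytic in $\kappa\in(-1,\kappa_b)$. It suffices to show that they are nonzero for $\kappa$ near $-1$. We treat $r_-$ and $\tau_-$; the other pair is handled in the same way.

Apply Lemma~\ref{lem:fact} to the scattering solution, and write $\Psi=e^{-izt}F+\overline{e^{-izt}\tilde F}$. As $y\to\pm\infty$, the map $v\mapsto\Psi$ acts on this solution as a nonzero constant times $(-\pt_y^2+\nu^2)(\pt_y\pm\nu)^2$, up to errors $O(e^{-\nu|y|})$. Hence $\tilde F=O(e^{-\nu|y|})$, and there are nonzero constants $a,a',a''$ such that
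\[
F=\begin{cases}ae^{iky}+a'r_-e^{-iky}+O(e^{\nu y}),& y\to-\infty,\\
a''\tau_-e^{iky}+O(e^{-\nu y}),& y\to+\infty .\end{cases}
\]
By \eqref{Psi},
\[
F(y)=ae^{iky}-\frac b{6ik}\int e^{ik|y-y'|}\rho^2\bigl(F-2e^{2i\vartheta}\tilde F\bigr)(y')\,dy' .
\]
The function $\tilde F$ satisfies the analogous equation, with $l$ in place of $k$ and with no free term.

As $\kappa\to-1$ we have $\nu\to0$ and $\rho=2\nu^2(1+o(1))\operatorname{sech}^2(\nu y)$, uniformly in $y$. So the integral operators have norm $O(\nu^2)$ on $e^{\nu|y|/4}L^\infty$. It follows that $a''\tau_-=a(1+O(\nu^2))$ and
\[
a'r_-=-\frac{2ab\nu^3}{3ik}\Bigl(\int_\R e^{(i-1)s/2}\operatorname{sech}^4s\,ds+o(1)\Bigr).
\]
The Fourier transform of $\operatorname{sech}^4$ is a multiple of $\xi(\xi^2+4)/\sinh(\pi\xi/2)$, so the last integral is not zero.
\end{proof}

\section{Expansion of the incoming multi-soliton}\label{sec3}

For $t\to-\infty$ the solitons are ordered from right to left. The \emph{neighbors} of $j$ are the indices $j\pm1$ that lie in $\{1,\dots,N\}$. For neighbors $i,j$ we put $\sigma_{ij}=|c_i-c_j|/2$.

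\subsection{Frequencies}
A \emph{wave} is a function $p(t,x)e^{i\zeta x-i\mu t}$, where $p$ is a polynomial and $\zeta,\mu\in\C$. It is \emph{free} if it is annihilated by $\cS$; in that case $\mu=\zeta^2$. Its \emph{frequency} at the $j$th soliton is
\[
z_j=\mu-c_j\zeta+\omega_j ,
\]
so that its exponential factor is a constant times $e^{i(\omega_j-z_j)t}e^{i\zeta y_j}$. Two of the $z_j$ determine $(\zeta,\mu)$. We put $z^*=-\bar z$. If three waves $w,w',w''$ have frequencies $z,z',z''$, then $w\overline{w'}w''$ has frequency $z+z'^*+z''$.

A wave decays in the direction from the soliton $i$ to its neighbor $j$ if and only if $\Im z_j>\Im z_i$. Let $k_j(z)$ be the square root of $z-\nu_j^2$ with positive imaginary part. A free wave has $z_j=(\zeta-c_j/2)^2+\nu_j^2$. Consequently, for a free wave,
\begin{equation}\label{dop}
\Im z_j>\Im z_i\quad\Longrightarrow\quad z_j=D_{ij}(z_i):=(k_i(z_i)+\sigma_{ij})^2+\nu_j^2 .
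\end{equation}

Let $Z_1,\dots,Z_N$ be the smallest sets that contain $0$, are closed under addition and under $*$, and satisfy $D_{ij}(Z_i)\subset Z_j$ for all neighbors $i,j$. Put $\underline\nu=\min\nu_j$, $\bar\nu=\max\nu_j$ and $\underline\sigma=\min\sigma_{ij}$.

\begin{lemma}\label{lem:Z}
\begin{enumerate}[\rm(i)]
\item Every nonzero $z\in Z_j$ has $\Im z\ge2\underline\sigma\,\underline\nu$. For each $\alpha$, only finitely many $z\in Z_j$ have $\Im z\le\alpha$.
\item Assume that $\underline\sigma>\bar\nu$. If $z$ is a sum of two nonzero elements of $Z_j$, or if $z^*\in D_{ij}(Z_i)$, then $\Im k_j(z)>\underline\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every nonzero element of $Z_j$ is a finite sum of generators $D_{ij}(z)$ and $D_{ij}(z)^*$, where $z\in Z_i$ is obtained in fewer steps. We have
\begin{equation}\label{ImD}
\Im D_{ij}(z)=\Im z+2\sigma_{ij}\Im k_i(z).
\end{equation}
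Since $k_i(0)=i\nu_i$, the lower bound in (i) follows by induction. In particular $\Re k_i\ge0$ on $Z_i$.

Let $\beta=\underline\nu\min(1,\underline\sigma/\bar\nu)$. We show by induction that $\Im k_j\ge\beta$ on $Z_j$. For the generators, with $k=k_i(z)+\sigma_{ij}$, we have
\[
\Im k_j(D_{ij}(z))=\Im k_i(z),\qquad
\Im k_j(D_{ij}(z)^*)=\Re\sqrt{k^2+2\nu_j^2}\ge\Re k\ge\underline\sigma\ge\beta .
\]
For sums, note that $\Im k_j(z)\ge\beta$ is equivalent to
\[
\Re z\le\frac{(\Im z)^2}{4\beta^2}+\nu_j^2-\beta^2 .
\]
If two nonzero elements $z,z'$ satisfy this inequality, then $z+z'$ satisfies it strictly, because $\Im z\Im z'/(2\beta^2)\ge2\bar\nu^2$. This completes the induction. It also proves (ii), where $\beta=\underline\nu<\underline\sigma$.

By \eqref{ImD}, an element with $\Im z\le\alpha$ is a sum of boundedly many generators, each of which comes from an element with imaginary part at most $\alpha-2\underline\sigma\beta$. Finiteness follows by induction.
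\end{proof}

\subsection{The formal solution}
Consider smooth functions of the form $e^{i(\omega_j-z)t}\sum_mt^mf_m(y_j)$, where the sum is finite. Suppose that, near each of $\pm\infty$, every $f_m$ is a finite sum of terms $y^pe^{i\zeta y}H(e^{-2\nu_j|y|})$ with $H$ holomorphic at $0$. Expanding $H$, we obtain two series of waves, the \emph{left} and \emph{right expansions} of the function. We always group the terms with the same $(\zeta,\mu)$.

For $z\in Z_j$, let $\cA_j(z)$ be the space of such functions that satisfy two conditions.
\begin{itemize}
\item On a side facing a neighbor $i$, every wave of the expansion has $z_i\in Z_i$.
\item On a side with no neighbor, every wave of the expansion decays.
\end{itemize}
We call such waves \emph{admissible}. The spaces $\cA_j(z)$ are stable under differentiation, and
\[
\cA_j(z)\,\overline{\cA_j(z')}\,\cA_j(z'')\subset\cA_j(z+z'^*+z'').
\]
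Each expansion of $Q_j$ has the form $\sum_{m\ge0}a_m|w|^{2m}w$ with $a_0\neq0$, where $w$ is a decaying free wave with $z_j=0$. By \eqref{dop}, $Q_j\in\cA_j(0)$.

\begin{lemma}\label{lem:solve}
Let $z\in Z_j\setminus\{0\}$ and $\cA=\cA_j(z)+\cA_j(z^*)$.
\begin{enumerate}[\rm(i)]
\item For every $F\in\cA$ there is $h\in\cA$ with $\cE'(Q_j)h=F$.
\item Let $w$ be a free wave with $z_j=z$ that is admissible and growing on the side facing a neighbor $i$. Then there is $h\in\cA$ with $\cE'(Q_j)h=0$ whose expansion on this side is $w$ plus waves with larger $\Im z_i$, and which decays on the other side.
\end{enumerate}
\end{lemma}

\begin{proof}
The operator $\cS$ is onto on the space of waves with given $(\zeta,\mu)$. In the variables $(t,y_j)$, a preimage can be found without raising the degree in $t$. The operator $\cN'(Q_j)$ maps an admissible wave to a series of admissible waves, whose rates of decay are larger by at least $2\nu_j$. So on each side we can solve the equation term by term with admissible waves. In case (ii) we start from $w$ on one side and from $0$ on the other. These are Frobenius series at a regular singular point, so they converge for large $|y_j|$.

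We cut off the two series. The remaining error has compact support in $y_j$. We remove it by Lemma~\ref{lem:inv}, starting with the highest power of $t$. The correction decays on both sides and solves the homogeneous equation for large $|y_j|$, so it too has Frobenius expansions.

Suppose that one of these contained a wave that is not admissible. A most slowly decaying such wave would be free. But a decaying free wave with $z_j\in\{z,z^*\}$ is admissible by \eqref{dop}.
\end{proof}

Let $\alpha_1<\alpha_2<\cdots$ be the imaginary parts of the nonzero elements of $\bigcup_jZ_j$. By Lemma~\ref{lem:Z}, $\alpha_n\to\infty$.

\begin{lemma}\label{lem:formal}
There are formal series
\[
U_j=Q_j+\sum_{n\ge1}h_{j,n},\qquad h_{j,n}\in\sum_{z\in Z_j,\ \Im z=\alpha_n}\cA_j(z),
\]
such that $\cE(U_j)=0$, and such that for $j<N$ the left expansion of $U_j$ equals the right expansion of $U_{j+1}$.
\end{lemma}

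\begin{proof}
Denote these two expansions by $W_j$ and $W_j'$. They are indexed by $Z_j\times Z_{j+1}$. We call $\max(\Im z_j,\Im z_{j+1})$ the \emph{level} of a wave, and $\Im z_j+\Im z_{j+1}$ its \emph{weight}. All waves that occur have positive weight. Only finitely many exponents lie below a given level.

Suppose that the terms with index less than $n$ have been chosen so that $\cE(U_j)$ has no term with $\Im z_j<\alpha_n$, and $W_j-W_j'$ has no wave of level less than $\alpha_n$. Adding $h_{j,n}$ preserves these properties. By Lemma~\ref{lem:solve}(i), we can choose $h_{j,n}$ so that $\cE(U_j)$ has no term with $\Im z_j=\alpha_n$. Then
\[
\cS(W_j-W_j')=\cN(W_j')-\cN(W_j)
\]
modulo waves of level greater than $\alpha_n$.

Let $w$ be a wave of least weight among the waves of level $\alpha_n$ in $W_j-W_j'$. Each term on the right-hand side is a product that contains a wave of $W_j-W_j'$. This factor has smaller weight than the product, and its level is not larger. Hence $w$ is free.

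The wave number of $w$ is not real, since its level is positive. So $\Im z_j\ne\Im z_{j+1}$. Suppose that $\Im z_j=\alpha_n>\Im z_{j+1}$; the other case is symmetric. By Lemma~\ref{lem:solve}(ii), we can remove $w$ by changing $h_{j,n}$. In this gap, the change introduces only waves of larger weight. In the gap on the other side of $Q_j$, if there is one, it introduces only waves of level greater than $\alpha_n$. After finitely many such steps, no mismatch of level $\alpha_n$ is left.
\end{proof}

\subsection{The exact solution}
Let $U_{j,n}=Q_j+\sum_{m\le n}h_{j,m}$. For $t\ll-1$, let $\chi_j(t,x)$ be a smooth partition of unity in which $\chi_j$ passes to $\chi_{j+1}$ on a unit interval around $x=(c_j+c_{j+1})t/2$. Put $u_n=\sum_j\chi_jU_{j,n}$. The next result contains Proposition~\ref{prop:ex}.

\begin{proposition}\label{prop:exact}
There is exactly one incoming multi-soliton $u$. For all $n$ and $s$,
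\begin{equation}\label{approx}
\|u(t)-u_n(t)\|_{H^s}=O(e^{\alpha_nt/2})\quad\text{as }t\to-\infty .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Existence.} Up to powers of $|t|$, a wave has size $e^{t\Im z_j}$ at $x=c_jt$, and size $e^{t(\Im z_i+\Im z_j)/2}$ halfway to the neighbor $i$. Therefore an element of $\cA_j(z)$, multiplied by $\chi_j$, is $O(|t|^Ce^{t\Im z/2})$ in $H^s$. Moreover, the facing expansions of $U_{j,n}$ and $U_{j+1,n}$ differ by waves of level greater than $\alpha_n$. It follows that
\[
\|\cE(u_n)\|_{H^s}+\|u_{n+1}-u_n\|_{H^s}=O(e^{\alpha_nt/2}).
\]

Let $s\ge3$, let $u$ solve \eqref{eq}, and put $e=u-u_n$. The only term in the equation for $e$ that contains $e_x$ is the transport term $i|u|^2e_x$. So the usual energy estimate gives
\[
\frac d{dt}\|e\|_{H^s}\le C_s\|e\|_{H^s}+\|\cE(u_n)\|_{H^s},
\]
as long as $\|e\|_{H^s}\le1$ and $-t$ is large. The constant $C_s$ does not depend on $n$.

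Take $n$ with $\alpha_n>2C_s$. The solutions with $u(-T)=u_n(-T)$ then satisfy \eqref{approx} uniformly in $T$. A weak limit as $T\to\infty$ is an incoming multi-soliton that satisfies \eqref{approx}. By the uniqueness proved next, it does not depend on $n$ or $s$.

\emph{Uniqueness.} Let $u$ be a solution just constructed, and let $u+e$ be any incoming multi-soliton. For small $\theta>0$, the quantity
\[
\mathsf n(t)=\sup_{t'\le t}e^{-\theta t'}\|e(t')\|_{H^1}
\]
is finite. Let $\Omega$ and $\mathsf c$ be smooth functions of $x/t$, constant near $\pm\infty$, and equal to $\omega_j$ and $c_j$ near $x/t=c_j$. Put
\begin{gather*}
\mathcal F=E(u+e)-E(u)-(E'(u),e)+\tfrac12(\Omega e,e)+\tfrac12(i\mathsf ce_x,e),\\
\mathcal R=E'(u+e)-E'(u)-E''(u)e .
\end{gather*}
We have $\|\mathcal R\|_{L^1}\lesssim\|e\|_{H^1}^2$. The conservation of energy and the local conservation laws for mass and momentum give
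\[
\mathcal F'=(u_t-i\Omega u+\mathsf cu_x,\mathcal R)+O(|t|^{-1}\|e\|_{H^1}^2)=O(|t|^{-1}\|e\|_{H^1}^2).
\]
Since $iQ_j$ and $\pt_xQ_j$ solve the equation linearized at $Q_j$, the time derivatives of $(e,Q_j)$ and $(e,i\pt_xQ_j)$ are $o(\|e\|_{H^1})$.

Let $e^\perp$ be the part of $e$ that is orthogonal to all $iQ_j$ and $\pt_xQ_j$. We localize \eqref{coer} around each soliton and integrate the above bounds from $-\infty$. This gives
\[
\|e^\perp\|_{H^1}^2\lesssim|\mathcal F|+\sum_j\bigl((e,Q_j)^2+(e,i\pt_xQ_j)^2\bigr)+o(\|e\|_{H^1}^2)=o\bigl(e^{2\theta t}\mathsf n(t)^2\bigr).
\]
Finally, the time derivatives of $(e,iQ_j)$ and $(e,\pt_xQ_j)$ are $O(\|e^\perp\|_{H^1})+o(\|e\|_{H^1})$. Integrating once more, we get $\mathsf n(t)\le o(1)\,\mathsf n(t)$. Hence $e=0$.
\end{proof}

\subsection{Repeated reflections}
Define $z^{(0)}=0\in Z_2$, $z^{(1)}=D_{21}(z^{(0)})\in Z_1$, $z^{(2)}=D_{12}(z^{(1)})\in Z_2$, and so on. Thus $z^{(m)}\in Z_j$, where $j=1$ for odd $m$ and $j=2$ for even $m$, and
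\[
k_j(z^{(m)})=m\sigma_{12}+i\nu_2 .
\]

\begin{lemma}\label{lem:gen}
Let $b\neq0$. For almost all parameters in $\Sigma_b^{(N)}$, the following statements hold for every $m\ge1$, with $j$ as above.
\begin{enumerate}[\rm(a)]
\item $z^{(m)}$ is not a sum of two nonzero elements of $Z_j$.
\item $(z^{(m)})^*\notin D_{ij}(Z_i)$ for every neighbor $i$ of $j$.
\item If $j=2$ and $N\ge3$, then $z^{(m)}\notin D_{32}(Z_3)$.
\item The coefficients $r_\pm,\tau_\pm$ of the $j$th soliton are defined and nonzero at $k=m\sigma_{12}+i\nu_2$.
\end{enumerate}
\end{lemma}

\begin{proof}
The elements of the sets $Z_j$ are the values of countably many expressions built from $0$ by the operations $+$, $*$ and $D_{ij}$. By Lemma~\ref{lem:Z}(i), each expression either vanishes identically or has positive imaginary part everywhere. So it is a real-analytic function of the numbers $\nu_j$ and $\sigma_{j,j+1}$, on all of $(0,\infty)^{2N-1}$.

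A failure of (a), (b) or (c) is one of countably many equalities between such functions. None of these equalities holds identically. Indeed, take a point where $\nu_2=\underline\nu$, $\underline\sigma>\bar\nu$ and, if $N\ge3$, $\sigma_{23}>m\sigma_{12}$. At this point (a) and (b) follow from Lemma~\ref{lem:Z}(ii). Statement (c) holds there because $\Re k_2\ge\sigma_{23}$ on $D_{32}(Z_3)$. So each equality holds only on a null set. The map from $\Sigma_b^{(N)}$ to $(0,\infty)^{2N-1}$ is a submersion, so the preimages are null too.

For (d), fix the $j$th soliton outside the exceptional set of Proposition~\ref{prop:refl}. Only countably many values of $\sigma_{12}$ are then excluded. We conclude by Fubini's theorem.
\end{proof}

\begin{proposition}\label{prop:tail}
For the parameters in Lemma~\ref{lem:gen} and every odd $m$, the right expansion of $U_1$ contains the wave $e^{i\zeta_mx-i\zeta_m^2t}$ with a nonzero constant coefficient. Here $\zeta_m$ is given by \eqref{zetam}.
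\end{proposition}

\begin{proof}
For $m\ge1$, let $w_m$ be the free exponential wave between $Q_1$ and $Q_2$ that has frequency $z^{(m)}$ at the soliton $j$ and frequency $z^{(m-1)}$ at the soliton $3-j$. We claim that $w_m$ occurs in the common expansion of Lemma~\ref{lem:formal} with a nonzero constant coefficient. This is true for $m=1$, since $w_1$ is the right tail of $Q_2$.

Assume the claim for $m$, and let $z=z^{(m)}$. By (b), $z\ne z^*$. Let $h$ be the component of $U_j$ in $\cA_j(z)+\cA_j(z^*)$. By (a), no term that is at least quadratic in $U_j-Q_j$ has frequency $z$ or $z^*$. Hence $\cE'(Q_j)h=0$.

On each side there are two growing free exponentials, with frequencies $z$ and $z^*$. By \eqref{dop}, (b) and (c), the only admissible one among these four is $w_m$. Subtract from $h$ the multiple of the scattering solution that has the same coefficient on $w_m$. The difference solves the homogeneous equation, and its expansions contain none of the four growing exponents. A fastest growing wave in such an expansion is necessarily free, so the difference decays on both sides. By Lemma~\ref{lem:inv}, applied to the highest power of $t$, the difference vanishes.

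Thus $h$ is a nonzero multiple of a scattering solution. By (d), its reflected wave $w_{m+1}$ has a nonzero constant coefficient, which proves the claim. Its transmitted wave has a nonzero constant coefficient as well. For odd $m$, this is the wave in the statement.
\end{proof}

\section{Solutions without radiation}\label{sec4}

In this section $u$ is an incoming multi-soliton that is global and bounded in $H^1$. We assume that
\begin{equation}\label{norad}
\lim_{t\to+\infty}\int_{x\ge V_0t}|u(t)|^2\,dx=0
\end{equation}
for some $V_0$, which we may take larger than every $|c_j|$.

By \eqref{approx}, $u$ is bounded in every $H^s$ for $t\le0$. By the local theory, $\|u_x\|_{L^4([t,t+1];L^\infty)}$ is bounded uniformly in $t$. So the energy estimate gives
\begin{equation}\label{Hs}
\|u(t)\|_{H^s}\le C_se^{C_s|t|}\quad\text{for all }t\in\R .
\end{equation}
Our aim is the following result.

\begin{proposition}\label{prop:band}
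For every $A>0$ there are $\Xi,\eta,C>0$ with the following property. If $R\ge1$ and $|t|\le\eta R$, there is a function $g$ such that
\[
\operatorname{supp}\hat g\subset[-\Xi,\Xi],\qquad\|g\|_{L^2}\le C,\qquad\|u(t)-g\|_{H^1(x\ge R)}\le Ce^{-AR}.
\]
\end{proposition}

\subsection{Virial identities}
From now on, let $\rho=|u|^2$ and $p=\Im(\bar uu_x)$. Then
\begin{equation}\label{laws}
\rho_t+\bigl(2p+\tfrac12\rho^2\bigr)_x=0,\qquad
p_t+\bigl(2|u_x|^2-\tfrac12\rho_{xx}+\rho p-\tfrac{2b}3\rho^3\bigr)_x=0 .
\end{equation}
The next lemma uses the fact that the derivative term is defocusing at positive speeds.

\begin{lemma}\label{lem:vir}
For every $V>V_0$, every $n$, and all $t\ge1$,
\[
\int_{x\ge Vt}|u(t)|^2\,dx+\int_t^{2t}\!\!\int_{Vs}^{Vs+1}|u_x(s,x)|^2\,dx\,ds\le C_{V,n}\,t^{-n}.
\]
\end{lemma}

\begin{proof}
We first show that $\|u(0)\|_{L^2(x\ge X)}=O(X^{-n})$ for all $n$. Let
\[
\mathsf m(r)=\sup_{-\sqrt X\le t\le0}\int_{x\ge r}\rho\,dx ,
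\]
where $r$ is comparable to $X$. The first law in \eqref{laws} and interpolation with $H^s$ give
\[
\mathsf m(2r)\lesssim e^{-\theta\sqrt X}+X^{-1/2}\mathsf m(r)^{1-1/(2s)} .
\]
Taking $s$ large and iterating finitely many times, we obtain the claim.

Next we prove, for even $n\ge0$ and every $V_1>V_0$, that
\begin{equation}\label{ind}
\int_{x\ge V_1(t+X)}\rho\,dx\lesssim(t+X)^{-n}\qquad(t\ge0,\ X\ge1).
\end{equation}
This is clear for $n=0$. Assume it for some $n$.

Choose a smooth convex function $\chi$ that vanishes on $(-\infty,V_1]$, such that $\chi''$ has compact support and is increasing near $V_1$. Then $\chi'\lesssim\chi''+\chi$. With $\tau=t+X$ and $\xi=x/\tau$, put
\[
I=\int\chi(\xi)\rho\,dx,\qquad J=\int\bigl(2\chi'(\xi)p+(\chi(\xi)-\xi\chi'(\xi))\rho\bigr)dx .
\]
Let $q=u_x-\frac i2\xi u$. From \eqref{laws} we compute
\begin{align*}
\tau I'&=J-I+\frac12\int\chi'\rho^2,\\
\tau J'&=\int\chi''\Bigl(4|q|^2+2\rho\Im(\bar uq)+\frac\xi2\rho^2-\frac{4b}3\rho^3\Bigr)-\frac1{\tau^2}\int\chi''''\rho .
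\end{align*}
By \eqref{norad} and the $H^1$-bound, $\rho$ is uniformly small on the support of $\chi$ when $X$ is large. Since $\xi\ge V_0>0$ there, \eqref{ind} yields
\begin{equation}\label{Jp}
\tau J'\ge\int\chi''\Bigl(|q|^2+\frac{V_0}4\rho^2\Bigr)-C\tau^{-n-2}.
\end{equation}
By \eqref{norad}, $J\to0$ as $t\to+\infty$. Hence $J\le C\tau^{-n-2}$.

The smallness of $\rho$ also gives $\frac12\int\chi'\rho^2\le I+C\int\chi''\rho^2$. So for a large constant $C_1$ we have $(I-C_1J)'\le C\tau^{-n-3}$. At $t=0$, both $I$ and $J$ decay faster than any power of $X$. Therefore
\[
I(t)\le CX^{-n-2}\quad\text{for all }t\ge0 .
\]
For a given $t$, we apply this with $X$ replaced by $\eps(t+X)$, where $\eps$ is small. We obtain \eqref{ind} with $n+2$ for any slightly larger $V_1$. As $V_1>V_0$ was arbitrary, the induction is complete.

The bound for the first term in the lemma follows from \eqref{ind}. For the second term, integration of \eqref{Jp} gives
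\[
\int_0^\infty\frac1\tau\int\chi''|q|^2\,dx\,dt\lesssim X^{-n-2}.
\]
It remains to take $V_1<V$ with $\chi''(V)>0$, and $X=\eps t$.
\end{proof}

\subsection{Exponential decay}
Fix $V>V_0$. Let $\chi_0$ be a smooth cutoff that equals $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$. Put
\[
\tilde u=\chi_0(x-V|t|)\,u,\qquad F=\cS\tilde u .
\]
Then $F=-\cN(u)$ for $x\ge V|t|+1$. As $t\to-\infty$, both $\tilde u$ and $F$ are exponentially small in $L^2$. By Lemma~\ref{lem:vir}, $F\in L^1(\R;L^2)$, and $\|\tilde u(t)\|_{L^2}$ decays faster than any power as $t\to+\infty$. So there are two Duhamel formulas:
\begin{equation}\label{duh}
\tilde u(t)=-i\int_{-\infty}^te^{i(t-s)\pt_x^2}F(s)\,ds=i\int_t^\infty e^{i(t-s)\pt_x^2}F(s)\,ds .
\end{equation}

For $\xi_0\in\R$ and $X>0$, let $\Pi_+^{\xi_0}$ be the Fourier multiplier with symbol
\[
\pi_+(\xi)=\sqrt{X/\pi}\int_{\xi_0}^\infty e^{-X(\xi-\xi')^2}d\xi',
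\]
and let $\Pi_-^{\xi_0}=1-\Pi_+^{\xi_0}$. We shall always use the first formula in \eqref{duh} with $\Pi_-$ and the second with $\Pi_+$.

\begin{lemma}\label{lem:filter}
Let $\pm(s-t)\ge0$, $r\in\R$ and $d>0$. If $f$ is supported in $x\le r+2\xi_0(s-t)-d$, then
\[
\bigl\|\Pi_\pm^{\xi_0}e^{i(t-s)\pt_x^2}f\bigr\|_{L^2(x\ge r)}\le\exp\Bigl(-\frac{d^2}{4(X+(s-t)^2/X)}\Bigr)\|f\|_{L^2}.
\]
\end{lemma}

\begin{proof}
Take the upper sign, and let $a>0$. The symbol $\pi_+$ is entire, and
\[
|\pi_+(\xi+ia)|\le\exp\bigl(Xa^2-X(\xi_0-\xi)_+^2\bigr).
\]
Conjugation by $e^{ax}$ replaces $\xi$ by $\xi+ia$. So the conjugated operator has norm at most
\[
\sup_\xi e^{-2a\xi(s-t)}|\pi_+(\xi+ia)|\le\exp\Bigl(-2a\xi_0(s-t)+a^2\Bigl(X+\frac{(s-t)^2}X\Bigr)\Bigr).
\]
We use the support conditions and optimize in $a$. The lower sign is treated in the same way.
\end{proof}

\begin{lemma}\label{lem:exp}
There are $\eps,\eta,C>0$ such that $\|u(t)\|_{H^1(x\ge R)}\le Ce^{-\eps R}$ whenever $|t|\le\eta R$.
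\end{lemma}

\begin{proof}
For $\Lambda>0$ and $t\ge-\Lambda$, put
\[
\Gamma_\Lambda(t)=\sqrt{\Lambda(\Lambda+t)},\qquad
\mathcal D(\Lambda)=\sup_{t\ge-\Lambda}\|\tilde u(t)\|_{L^2(x\ge Vt+\Gamma_\Lambda(t))}.
\]
Then $\mathcal D(\Lambda)\to0$ as $\Lambda\to\infty$. We claim that, for some $c_0>0$ and all large $\Lambda$,
\begin{equation}\label{rec}
\mathcal D(\Lambda)\le Ce^{-c_0\Lambda}+C\,\mathcal D(3\Lambda/4)^{4/3}.
\end{equation}
The times $t\le-\Lambda/2$ contribute $O(e^{-c_0\Lambda})$, and so do the times $s\le-\Lambda/2$ in \eqref{duh}. Fix $t\ge-\Lambda/2$ and choose
\[
X=\Lambda+t,\qquad w=\tfrac12\sqrt{\Lambda/X},\qquad2\xi_0=V+w,\qquad r=Vt+\Gamma_\Lambda(t).
\]
Then $r+2\xi_0(s-t)=Vs+\ell(s)$, where $\ell(s)=w(X+\Lambda+s)$ is the tangent line to the concave function $\Gamma_\Lambda$ at $t$. For $s\ge-\Lambda/2$ we have
\[
\Gamma_{3\Lambda/4}(s)\le\tfrac{\sqrt3}2\Gamma_\Lambda(s)\le\tfrac78\ell(s).
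\]
Write $\tilde u=\Pi_+^{\xi_0}\tilde u+\Pi_-^{\xi_0}\tilde u$, and split $F(s)$ at the point $x=Vs+\Gamma_{3\Lambda/4}(s)$.

To the left part we apply Lemma~\ref{lem:filter} with $d=\ell(s)/8$. Since $|s-t|\le X+\Lambda+s$, the exponent is at least $w^2X/512=\Lambda/2048$. As $F\in L^1L^2$, this part contributes $O(e^{-c_0\Lambda})$.

The right part meets the strip $V|s|\le x\le V|s|+1$ only when $-s\gtrsim\Lambda$, and there $F$ is exponentially small. To the right of the strip it equals $-\cN(u)$ on a half-line $\mathcal H_s$. By the $H^1$-bound and the Gagliardo--Nirenberg inequality,
\[
\|\cN(u)\|_{L^1(\mathcal H_s)}\lesssim\|u\|_{L^2(\mathcal H_s)}^{3/2}\le\mathcal D(3\Lambda/4)^{4/3}\,\|\tilde u(s)\|_{L^2}^{1/6}.
\]
The last factor belongs to $L^{4/3}(\R)$. The Strichartz estimate from $L^{4/3}_sL^1_x$ to $L^2_x$ now proves \eqref{rec}.

Choose $\delta>0$ with $C\delta^{1/3}\le\frac12$. Then choose $\Lambda_0$ large and $\eps_0>0$ small, so that $\mathcal D(\Lambda)\le\delta e^{-\eps_0\Lambda}$ on $[3\Lambda_0/4,\Lambda_0]$, and $Ce^{-c_0\Lambda}\le\frac\delta2e^{-\eps_0\Lambda}$ for $\Lambda\ge\Lambda_0$. By \eqref{rec}, the bound $\mathcal D(\Lambda)\le\delta e^{-\eps_0\Lambda}$ extends to all $\Lambda\ge\Lambda_0$.

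Taking $\Lambda=R/2$, we get the lemma with $L^2$ in place of $H^1$. We conclude by interpolation with \eqref{Hs}, after decreasing $\eta$.
\end{proof}

\subsection{High frequencies}
\begin{proof}[Proof of Proposition~\ref{prop:band}]
We prove the statement with the stronger bound $\|g\|_{L^2}\le\|\tilde u(t)\|_{L^2}$. Only large $R$ need be considered. By Lemma~\ref{lem:exp}, the statement holds for $A=\eps$, with $g=0$. We assume it for some $A\ge\eps$, with constants $\Xi$ and $\eta$, and we deduce it for $A+\eps$.

Choose $\delta>0$ with $(1-\delta)^2(A+2\eps)>A+\eps$. Let $\Xi'\ge10\Xi$ be large and let $\eta'$ be small. For $|t|\le\eta'R$, put
\[
X=\delta R/\Xi',\qquad R_s=(1-\delta)R+\Xi'|s-t| .
\]
Then $|s|\le\eta R_s$ and $R_s\ge V|s|+1$ for all $s$. Let $g_s$ be the function given by the hypothesis for $(s,R_s)$. We write
\[
F(s)=-\cN(g_s)+F_1(s)+F_2(s),
\]
where $F_1$ is supported in $x\ge R_s$ and $F_2$ in $x\le R_s$. Thus $F_1=\cN(g_s)-\cN(u)$ on $x\ge R_s$. The hypothesis and Lemma~\ref{lem:exp} give
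\[
\|F_1(s)\|_{L^2}\lesssim e^{-(A+2\eps)R_s}.
\]
Moreover, $\|\cN(g_s)\|_{L^2}+\|F_2(s)\|_{L^2}\lesssim\|\tilde u(s)\|_{L^2}+\|F(s)\|_{L^2}$, and the right-hand side is integrable.

Consider $\Pi_+^{\Xi'}\tilde u(t)$ and $\Pi_-^{-\Xi'}\tilde u(t)$ on $x\ge R$. The spectrum of $\cN(g_s)$ lies in $[-5\Xi,5\Xi]$. There both symbols are at most $e^{-X\Xi'^2/4}=e^{-\delta\Xi'R/4}$. To $F_2$ we apply Lemma~\ref{lem:filter} with $r=R$ and $d=\delta R+\Xi'|s-t|$. Since
\[
d^2\ge\delta\Xi'R\,\bigl(X+(s-t)^2/X\bigr),
\]
this gives the same factor $e^{-\delta\Xi'R/4}$. If $\Xi'$ is large enough, \eqref{duh} therefore yields
\[
\bigl\|(\Pi_+^{\Xi'}+\Pi_-^{-\Xi'})\tilde u(t)\bigr\|_{L^2(x\ge R)}\lesssim e^{-(1-\delta)(A+2\eps)R}.
\]

The symbol of $1-\Pi_+^{\Xi'}-\Pi_-^{-\Xi'}$ takes values in $[0,1]$, and it is at most $e^{-\delta\Xi'R}$ for $|\xi|\ge2\Xi'$. Let $g$ be the part of $(1-\Pi_+^{\Xi'}-\Pi_-^{-\Xi'})\tilde u(t)$ with frequencies in $[-2\Xi',2\Xi']$. Then $\|g\|_{L^2}\le\|\tilde u(t)\|_{L^2}$ and
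\[
\|u(t)-g\|_{L^2(x\ge R)}\lesssim e^{-(1-\delta)(A+2\eps)R}.
\]
We interpolate with \eqref{Hs} at an order greater than $1/\delta$, and then decrease $\eta'$. This gives the bound $Ce^{-(A+\eps)R}$ in $H^1(x\ge R)$.
\end{proof}

\section{Proof of inelasticity}\label{sec5}

\begin{proof}[Proof of Theorem~\ref{thm}]
Let the parameters be as in Lemma~\ref{lem:gen}. Suppose that $u$ is global and bounded in $H^1$, and that \eqref{rad} fails for some $V$. Then \eqref{norad} holds.

Put $A=10\nu_2$, and let $\Xi,\eta$ be given by Proposition~\ref{prop:band}. Fix an odd $m$ such that
\[
\xi_*:=\Re\zeta_m\ge\Xi+3A .
\]
Fix $\eta'\in(0,\eta)$ such that $2\xi_*\eta'\le1$ and $\eta'\max_j|c_j|\le\frac14$. We consider the Gaussian transform
\[
\mathcal Tf(x)=\frac1{\sqrt{4\pi X}}\int e^{-(x-x')^2/(4X)}e^{i\xi_*(x-x')}f(x')\,dx',
\]
which is the Fourier multiplier $e^{-X(\xi-\xi_*)^2}$. We evaluate it along a ray $(t,x,X)=R\,(t_0,x_0,X_0)$ as $R\to\infty$, where
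\begin{equation}\label{box}
-\eta'<t_0<-\frac{\eta'}2,\qquad2<x_0<3,\qquad\frac1{8A}<X_0<\frac1{4A}.
\end{equation}
For $x'\le R$ we have
\begin{equation}\label{gauss}
\frac{(x-x')^2}{4X}\ge AR+2A(R-x')+\frac{(R-x')^2}{4X}.
\end{equation}

Let $g$ be the function in Proposition~\ref{prop:band}. On the support of $\hat g$ the multiplier is at most $e^{-9A^2X}\le e^{-AR}$. So $|\mathcal Tg(x)|\lesssim e^{-AR}$. The difference $u(t)-g$ is bounded, and it is $O(e^{-AR})$ on $x'\ge R$. By \eqref{gauss},
\begin{equation}\label{small}
|\mathcal T[u(t)](x)|\lesssim e^{-AR}.
\end{equation}

We now compute the same quantity from Section~\ref{sec3}. Choose $n$ such that $\alpha_n\eta'/4\ge A$ and $\alpha_n\ge\Im z^{(m)}$. By \eqref{approx},
\[
u(t,x')=U_{1,n}(t,x')+O(e^{-AR})\quad\text{for }x'\ge R .
\]
In this region $y_1\ge R/2$ for large $R$. The right expansion of $U_{1,n}$ has finitely many waves with $\Im\zeta\le2A$, and the remainder is $O(R^Ce^{-AR})$. Each of these waves has $\Im z_1\ge0$ and $\Im\zeta>0$, so it is $O(R^C)$ at $x'=R$. By \eqref{gauss}, extending it to $x'\le R$ changes its transform by $O(R^Ce^{-AR})$.

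The transform of a wave with exponents $(\zeta,\mu)$ is a polynomial in $R$ times $e^{\lambda R}$, where
\[
\lambda=i\zeta x_0-i\mu t_0-X_0(\zeta-\xi_*)^2 .
\]
Choose the point in \eqref{box} so that the finitely many waves give distinct values of $\lambda$. By \eqref{small}, the resulting exponential polynomial is $O(e^{-9\nu_2R})$. Its Laplace transform therefore has no pole with real part greater than $-9\nu_2$. So it has no nonzero term with $\Re\lambda>-9\nu_2$.

By Proposition~\ref{prop:tail}, however, it has a nonzero term with $(\zeta,\mu)=(\zeta_m,\zeta_m^2)$. For this term,
\[
\Re\lambda=-\nu_2x_0+2\xi_*\nu_2t_0+X_0\nu_2^2\ge-4\nu_2 .
\]
This contradiction proves the theorem.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFS09} W. K. Abou Salem, J. Fr\"ohlich, and I. M. Sigal, \emph{Colliding solitons for the nonlinear Schr\"odinger equation}, Comm. Math. Phys. \textbf{291} (2009).

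\bibitem{CGNT} S.-M. Chang, S. Gustafson, K. Nakanishi, and T.-P. Tsai, \emph{Spectra of linearized operators for NLS solitary waves}, SIAM J. Math. Anal. \textbf{39} (2007).

\bibitem{CO06} M. Colin and M. Ohta, \emph{Stability of solitary waves for derivative nonlinear Schr\"odinger equation}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{23} (2006).

\bibitem{CF21} R. C\^ote and X. Friederich, \emph{On smoothness and uniqueness of multi-solitons of the non-linear Schr\"odinger equations}, Comm. Partial Differential Equations \textbf{46} (2021).

\bibitem{FH} N. Fukaya and M. Hayashi, \emph{Instability of degenerate solitons for nonlinear Schr\"odinger equations with derivative}, arXiv:2102.13014.

\bibitem{GSS} M. Grillakis, J. Shatah, and W. Strauss, \emph{Stability theory of solitary waves in the presence of symmetry, II}, J. Funct. Anal. \textbf{94} (1990).

\bibitem{H21} M. Hayashi, \emph{Potential well theory for the derivative nonlinear Schr\"odinger equation}, Anal. PDE \textbf{14} (2021); arXiv:2011.08066.

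\bibitem{H22} M. Hayashi, \emph{Stability of algebraic solitons for nonlinear Schr\"odinger equations of derivative type: variational approach}, Ann. Henri Poincar\'e \textbf{23} (2022); arXiv:2011.08029.

\bibitem{KN78} D. J. Kaup and A. C. Newell, \emph{An exact solution for a derivative nonlinear Schr\"odinger equation}, J. Math. Phys. \textbf{19} (1978).

\bibitem{KPV03} C. E. Kenig, G. Ponce, and L. Vega, \emph{On unique continuation for nonlinear Schr\"odinger equations}, Comm. Pure Appl. Math. \textbf{56} (2003).

\bibitem{Ma22} Y. Martel, \emph{Asymptotic stability of solitary waves for the 1D cubic-quintic Schr\"odinger equation with no internal mode}, Probab. Math. Phys. \textbf{3} (2022).

\bibitem{MM06} Y. Martel and F. Merle, \emph{Multi solitary waves for nonlinear Schr\"odinger equations}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{23} (2006).

\bibitem{MM11a} Y. Martel and F. Merle, \emph{Description of two soliton collision for the quartic gKdV equation}, Ann. of Math. \textbf{174} (2011).

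\bibitem{MM11b} Y. Martel and F. Merle, \emph{Inelastic interaction of nearly equal solitons for the quartic gKdV equation}, Invent. Math. \textbf{183} (2011).

\bibitem{MM15} Y. Martel and F. Merle, \emph{On the nonexistence of pure multi-solitons for the quartic gKdV equation}, Int. Math. Res. Not. IMRN (2015).

\bibitem{MM18} Y. Martel and F. Merle, \emph{Inelasticity of soliton collisions for the 5D energy critical wave equation}, Invent. Math. \textbf{214} (2018).

\bibitem{Mo24} A. Moutinho, \emph{Collision of two solitons for 1d nonlinear Schr\"odinger equation with the same mass}, preprint (2024).

\bibitem{Mu10} C. Mu\~noz, \emph{On the inelastic two-soliton collision for gKdV equations with general nonlinearity}, Int. Math. Res. Not. IMRN (2010).

\bibitem{O14} M. Ohta, \emph{Instability of solitary waves for nonlinear Schr\"odinger equations of derivative type}, SUT J. Math. \textbf{50} (2014).

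\bibitem{Oz96} T. Ozawa, \emph{On the nonlinear Schr\"odinger equations of derivative type}, Indiana Univ. Math. J. \textbf{45} (1996).

\bibitem{P11} G. Perelman, \emph{Two soliton collision for nonlinear Schr\"odinger equations in dimension 1}, Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire \textbf{28} (2011).

\bibitem{T22} Phan Van Tin, \emph{Construction of multi-solitons and multi kink-solitons of derivative nonlinear Schr\"odinger equations}, Nonlinear Anal. \textbf{221} (2022).

\end{thebibliography}

\end{document}
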